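# Convergence of the piecewise linear BGN and Bao–Li schemes for closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence of the fully discrete, mass-lumped, piecewise linear parametric finite element methods of Barrett–Garcke–Nürnberg (BGN), Bao–Zhao and Bao–Li for closed surfaces in $\mathbb R^3$. The result covers surface diffusion and mean curvature flow, with isotropic or weakly anisotropic energy. The schemes are unmodified, and the initial surface is any quasi-uniform inscribed triangulation. For $h^{2-\varepsilon}\le\tau\le h^\varepsilon$, the Hausdorff error is $O(\tau)$ on every compact interval of smooth existence. We also prove that the mesh does not degenerate, and we identify the limiting motion of the vertices.

## 1. Introduction

### 1.1 The flows and the schemes

Let $\gamma$ be smooth, positive and positively one-homogeneous on $\mathbb R^3\setminus\{0\}$. Put $\xi=\nabla\gamma$ and $H=\nabla^2\gamma$, and assume that $H(n)$ is positive definite on $n^\perp$. On a closed surface $\Gamma$ with outer normal $n$, let $\kappa=\operatorname{div}_\Gamma\xi(n)$. We consider the flows with normal velocity
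$$V_n=-\mathcal M\kappa,\qquad \mathcal M=(-\Delta_\Gamma)^j,\qquad j\in\{0,1\}.\tag{1}$$
These are anisotropic mean curvature flow ($j=0$) and anisotropic surface diffusion ($j=1$).

For a smooth function $k$ on the unit sphere, Bao and Li [3] define
$$Z(n)=\gamma I-n\xi^T-\xi n^T+k\,nn^T.$$
We assume
$$z(n):=k-|\xi|^2/\gamma\ \ge\ \lambda_{\max}(H(n)).\tag{2}$$
This holds for every large constant $k$. It also follows from their energy-stability condition $k\ge k_0$, as shown in Section 2.

For a map $f$ from an oriented surface to $\mathbb R^3$, put $J(f)=\partial_1f\times\partial_2f$, with derivatives along a positive orthonormal tangent frame $e_1,e_2$. Then
$$J(\mathrm{id}+f)=n+J'f+J(f),\qquad J'f=(\operatorname{div}f)\,n-\sum_i(n\cdot\partial_if)\,e_i .$$

Let $S=S^m$ be a triangulated surface with vertices $X_i^m$. Let $V$ be its continuous piecewise linear space and $(\cdot,\cdot)_S^h$ the mass-lumped inner product. Put $\mathfrak m_S(f,g)=(f,g)^h_S$ if $j=0$, and $\mathfrak m_S(f,g)=\int_S\nabla f\cdot\nabla g$ if $j=1$. One time step finds $(u,\mu_h)\in V^3\times V$ with
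$$\begin{aligned}
(u\cdot n^\theta,\psi)_S^h+\tau\,\mathfrak m_S(\mu_h,\psi)&=0&&(\psi\in V),\\
(\mu_hn^\theta,\omega)^h_S&=\int_SZ(n_S)\nabla(\mathrm{id}+u):\nabla\omega&&(\omega\in V^3),
\end{aligned}\tag{3}$$
and sets $X_i^{m+1}=X_i^m+u_i$. Here $\theta\in\{0,\frac12\}$, $n^0=n_S$, and $n^{1/2}=\int_0^1J(\mathrm{id}+su)\,ds$.

For $\gamma=|\cdot|$ and $k=2$ we have $Z=I$. Then $\theta=0$ gives the original BGN schemes [5], and $\theta=\frac12$, $j=1$ gives the Bao–Zhao scheme [4]. For general $\gamma$, the case $\theta=\frac12$, $j=1$ is the scheme of [3]. That paper proves volume conservation and energy dissipation, and observes convergence numerically.

### 1.2 Previous results

The convergence theorems known to me for unstabilized BGN methods all concern isotropic mean curvature flow.

* For planar curves, Rao [13] proved convergence when $h\le c\tau^2$, and Y. Li [11] proved it when $\tau=h^2$. Both results include linear elements.
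* For closed surfaces, Y. Li [12] proved convergence of an exactly integrated isoparametric version with elements of degree at least six and $\tau\asymp h^2$.

Convergence is also known for other algorithms with higher-order elements. These include Dziuk's method [1], a stabilized BGN method for curves [2], a minimal-deformation-rate method [8], and the methods of Kovács, Li and Lubich [9, 10], which evolve the normal and curvature as additional unknowns.

To my knowledge, no convergence theorem was known for the piecewise linear BGN scheme on surfaces, for the schemes (3) for surface diffusion, or for their anisotropic versions. We treat all three.

### 1.3 The theorem

Let $\Gamma_*(t)$, $0\le t\le T$, be a smooth solution of (1) consisting of closed connected embedded surfaces. Put $\Sigma=\Gamma_*(0)$ and $t_m=m\tau$. Assume that:

* the vertices of $S^0$ lie on $\Sigma$;
* its triangles have diameter at most $h$ and inradius at least a fixed multiple of $h$;
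* the closest-point projection $S^0\to\Sigma$ is an orientation-preserving homeomorphism.

On any smooth closed surface define
$$\mathcal T(f,\omega)=\int_\Gamma Z\nabla f:\nabla\omega-\theta\int_\Gamma\kappa\,\omega\cdot J'f .$$
We will see that there is a unique smooth field $v_*$ on $\Gamma_*(t)$ with
$$v_*\cdot n=-\mathcal M\kappa,\qquad \mathcal T(v_*,\omega)=0\quad\text{for all tangent fields }\omega.\tag{4}$$
Let $Y_*(t):\Sigma\to\Gamma_*(t)$ be its flow. For nodal data write
$$\|f\|_{\rm Lip}=\max_i|f_i|+h^{-1}\max_{\text{edges }il}|f_i-f_l| .$$

**Theorem.** *Let $j\in\{0,1\}$, $\theta\in\{0,\frac12\}$ and $0<\varepsilon<1$. There are $h_0,c_1,C>0$ such that, if $h\le h_0$ and*
$$h^{2-\varepsilon}\le\tau\le h^\varepsilon ,$$
*then the following hold up to time $T$.*

**(a)** *Each step (3) has exactly one solution with $\|\nabla u\|_{L^\infty}\le c_1$. For $\theta=0$ there is no other solution. The surfaces $S^m$ are embedded, and their triangulations are uniformly shape regular and quasi-uniform.*

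**(b)** *In the Hausdorff distance,*
$$d_H(S^m,\Gamma_*(t_m))\le C\tau .$$
*More precisely, there is a smooth function $\rho$, independent of $h$ and $\tau$, such that the normal graph $\Gamma^m$ of $\tau\rho(t_m)$ over $\Gamma_*(t_m)$ satisfies*
$$d_H(S^m,\Gamma^m)\le Ch^{-\varepsilon/10}(h^2+\tau^2).$$
*The normals converge uniformly, with error at most $Ch^{-\varepsilon/10}(h+\tau)$.*

**(c)** *The vertices, and the potential $\mu_h$ computed on $S^m$, satisfy*
$$\|X^m-Y_*(t_m,X^0)\|_{\rm Lip}+\max_i\big|\mu_{h,i}-\kappa(Y_*(t_m,X_i^0))\big|\le Ch^{-\varepsilon/10}\Big(\tau+\frac{h^2}\tau\Big).$$

The theorem covers $\tau=h^s$ for every $0<s<2$. Since $\varepsilon$ may be decreased, the loss $h^{-\varepsilon/10}$ is an arbitrarily small power. The endpoint $\tau\asymp h^2$, used in the experiments of [3], is not covered.

For the original BGN scheme, (4) is the minimal-deformation-rate velocity derived formally by Hu and Li [7]. Part (c) proves this limit for surfaces. It also shows that the equation for the limit of the volume-preserving schemes contains an additional curvature term.

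The main obstacle is that linear elements have $H^1$ error $O(h)$, which the two-dimensional inverse inequality turns into an $O(1)$ bound for the normals. We therefore estimate the height of $S^m$, its gradient and the tangential drift in maximum norms. We measure height along the Cahn–Hoffman vector $\xi$, which decouples the principal part of the scheme.

Comparing with a projected mesh is an idea of Bai and Li [1]. Correcting the reference flow is classical, and was used for BGN methods in [11, 12]. Lemma 3 uses Campanato's iteration, applied to finite elements in [6].

**Notation.** We write $\|\cdot\|_r$ and $\|\cdot\|_{l,r}$ for the $L^r$ and $W^{l,r}$ norms, and $\ell=|\log h|$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $h,\tau,m$, and $h$ is always small. We use the embeddings $W^{1,1}\subset L^2$ and $W^{1,2}\subset L^r$ ($r<\infty$) without comment.

## 2. The continuous structure

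Put $\nu=\xi(n)/\gamma(n)$. Homogeneity gives $\nu\cdot n=1$ and $Hn=0$. Direct calculation gives
$$Z\nu=zn,\qquad (x+c\nu)\cdot Z(x+c\nu)=\gamma|x|^2+zc^2\quad(x\perp n).\tag{5}$$
So $Z$ is positive definite. The condition $k\ge k_0$ of [3] says that $(x\cdot Zx)(x'\cdot Zx')\ge\gamma(x\times x')^2$ for all $x,x'$. Taking $x=e_1+s\nu$, $x'=e_2$ and comparing terms of order $s^2$ gives (2).

On a smooth closed connected surface $\Gamma$ define
$$a(f,\chi)=\int H\nabla f\cdot\nabla\chi+f\chi,\qquad b(f,\chi)=\int z\nabla f\cdot\nabla\chi+f\chi .$$
Let $\mathcal A,\mathcal B$ be the associated differential operators. The energy $W(f)=\int_\Gamma\gamma(J(f))$ has, at the identity, the variations $W'[\omega]=\int\kappa\,\omega\cdot n$ and
$$W''[f,\omega]=\int HJ'f\cdot J'\omega+\xi\cdot(\partial_1f\times\partial_2\omega+\partial_1\omega\times\partial_2f).$$

A *first-order form* is a bilinear integral with smooth coefficients and at most one derivative in each term. Integration by parts puts that derivative on either argument. We write $\equiv$ for equality modulo such forms.

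**Lemma 1.** *For vector fields $f$,*
$$\mathcal T(f,f)\ge c\|f\|_{1,2}^2-C\|f\cdot n\|_2^2 .\tag{6}$$
*For scalar $f$,*
$$W''[f\nu,\omega]\equiv a(f,\omega\cdot n),\qquad \mathcal T(f\nu,\omega)\equiv\mathcal T(\omega,f\nu)\equiv b(f,\omega\cdot n).\tag{7}$$

*Proof.* Write $\partial_if=x_i+c_i\nu$ with $x_i\perp n$, and put $\mathbf c=c_1e_1+c_2e_2$. By (2) and (5), the integrand of $W''[f,f]$ is
$$H\mathbf c\cdot\mathbf c+2\gamma\,n\cdot(x_1\times x_2)\le z|\mathbf c|^2+\gamma(|x_1|^2+|x_2|^2)=Z\nabla f:\nabla f .$$
If $f$ is smooth and tangent, its flow leaves $W$ unchanged. Differentiating twice gives $W''[f,f]=-W'[\partial_ff]=\int\kappa f\cdot J'f$. Hence, for all tangent $f\in W^{1,2}$,
$$\mathcal T(f,f)\ge(1-\theta)\int Z\nabla f:\nabla f .$$
This is positive unless $f=0$, because no nonzero constant vector is everywhere tangent.

If (6) failed, there would be $f_i$ with $\|f_i\|_{1,2}=1$, $\|f_i\cdot n\|_2\to0$ and $\limsup\mathcal T(f_i,f_i)\le0$. Any weak limit is tangent, and vanishes by lower semicontinuity. Then $f_i\to0$ in $L^2$, contradicting Gårding's inequality. The constants in (6) are uniform over compact smooth families of surfaces, since the inequality is stable under perturbation.

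For (7), the term of $W''$ containing $\xi$ is a sum of Jacobian determinants with smooth coefficients. It is a first-order form by Stokes' theorem. For the other terms use
$$HJ'\omega=-H\big(\nabla(\omega\cdot n)-(\nabla n)^T\omega\big),\qquad Z\nu=zn,\qquad \nu\cdot n=1.\qquad∎$$

By (6) and the Lax–Milgram theorem, (4) has a unique solution. Elliptic regularity makes it smooth in space and time.

**Lemma 2.** *There is a smooth $\rho$ on $\Sigma\times[0,T]$, independent of $\tau$ and zero at $t=0$, with the following property. Put*
$$Y=Y_*+\tau\rho\,n_*,\qquad Y^m=Y(t_m),\qquad \Gamma^m=Y^m(\Sigma),$$
*where $n_*$ is the normal of $\Gamma_*$. Define $v$ on $\Gamma^m$ by $Y^{m+1}=(\mathrm{id}+\tau v)\circ Y^m$. Then there is a function $\mu=\kappa+O(\tau)$ on $\Gamma^m$ such that $v,\mu$ are uniformly smooth and*
$$v\cdot(n+\theta\tau J'v)+\mathcal M\mu=O(\tau^2),\qquad
\Big|\int(\kappa-\mu)\,n\cdot\omega+\tau\mathcal T(v,\omega)\Big|\lesssim\tau^2\|\omega\|_{1,1}.\tag{8}$$

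*Proof.* By (4) there is a smooth $\mu_1$ with $\mathcal T(v_*,\omega)=\int\mu_1\,\omega\cdot n$ for all fields $\omega$ on $\Gamma_*(t)$. Identify the surfaces through $\Sigma$ and take $\mu=\kappa+\tau\mu_1$. The second estimate holds for any smooth $\rho$, since $(\Gamma^m,v)$ is a smooth $O(\tau)$ perturbation of $(\Gamma_*(t_m),v_*)$.

By Taylor expansion, the first expression in (8) equals
$$\tau\big(\partial_t\rho+\mathcal L\rho+\tfrac12\partial_t^2Y_*\cdot n_*+\theta v_*\cdot J'v_*+\mathcal M\mu_1\big)+O(\tau^2).$$
Here $\partial_t+\mathcal L$ is the linearization of (1), and $\mathcal L$ has the principal part of $\mathcal M\mathcal A$. Choose $\rho$ to solve the linear parabolic equation that makes the bracket vanish. ∎

## 3. Finite element setting and two linear estimates

Near $\Gamma=\Gamma^m$ use the coordinates $x=\pi(x)+\mathcal D(x)\,\nu(\pi(x))$, with $\pi(x)\in\Gamma$. Call $S^m$ *admissible* if
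$$\|X^m-Y^m(X^0)\|_{\rm Lip}\le c_0,$$
where $c_0$ is a small fixed constant.

Suppose $S=S^m$ is admissible. The piecewise affine map $S^0\to S$, lifted to $\Sigma$, is $O(c_0+h)$-close to $Y^m$ in $W^{1,\infty}$. Composing with $(Y^m)^{-1}\pi$ gives a self-map of $\Sigma$ close to the identity in $W^{1,\infty}$. Such a map is an orientation-preserving bi-Lipschitz homeomorphism. Thus $S$ is embedded, uniformly shape regular and quasi-uniform, and it is a graph
$$\mathbf x(y)=y+D(y)\nu(y),\qquad y\in\Gamma .$$

We transfer $V$ and nodal interpolation $I_h$ to $\Gamma$ by $\pi$. The nodes are $y_i=\pi(X_i^m)$. Put $d=I_hD$. Since $D$ is the restriction of the smooth function $\mathcal D$ to $S$,
$$\|D-d\|_\infty+h\|D-d\|_{1,\infty}\lesssim h^2.\tag{9}$$

The standard interpolation and inverse estimates hold, including $\|f\|_\infty\lesssim\ell\|f\|_{1,2}$ on $V$. Let $[f]$ be the piecewise constant function equal to $\sup|f|$ on each element. For $f\in V$ we have $\|[f]\|_r\lesssim\|f\|_r$, and similarly for $\nabla f$. For smooth $c$ we have the superapproximation estimate
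$$[(1-I_h)(cf)]+h[\nabla(1-I_h)(cf)]\lesssim h^2([f]+[\nabla f])\lesssim h[f].\tag{10}$$
In particular, (10) bounds $\omega\cdot n$ for $\omega$ in
$$V_T=\{\omega\in V^3:\ \omega_i\cdot n(y_i)=0\text{ for all }i\}.$$

Let $G_s$ be mollification on $\Sigma$ at scale $s$, defined by a fixed partition of unity and an even kernel in charts. Transfer it to $\Gamma^m$ by $Y^m$, and put $\Pi=I_hG_h$. For $0\le i\le l\le2$,
$$\|G_sf\|_{l,r}\lesssim s^{i-l}\|f\|_{i,r},\qquad\|f-G_sf\|_{i,r}\lesssim s^{l-i}\|f\|_{l,r}.$$
Consequently $\|f-\Pi f\|_{i,r}\lesssim h^{l-i}\|f\|_{l,r}$ when $i\le1$.

Finally define a discrete inner product on $V$ by
$$\langle f,g\rangle=\int I_h(fg\nu)\cdot n=\sum_ic_if_ig_i,\qquad c_i\asymp h^2.$$
Interpolation and inverse estimates give
$$\Big|\langle f,\Pi\psi\rangle-\int f\psi\Big|\lesssim h\|f\|_\infty\|\psi\|_{1,1}.\tag{11}$$

**Lemma 3.** *Let $A$ be a coefficient tensor, bounded in $C^1$, with $AG:G\ge c|G|^2$. If a scalar or vector finite element function $f$ satisfies $|\int A\nabla f:\nabla\chi|\le F\|\chi\|_{1,1}$ for all finite element $\chi$, then*
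$$\|f\|_{1,\infty}\lesssim\|f\|_{1,2}+\ell F .$$

*Proof.* Work in a smooth chart centred at an arbitrary point. Let $g(r)$ be the root mean square of $\nabla f$ on $B_r$, and $e(r)$ its root mean square deviation from its mean there. Let $A_0$ be the coefficient at the centre, and put $F_r=F+rg(r)$. For every affine $f_0$ and every finite element $\chi$ supported in $B_r$,
$$\Big|\int A_0\nabla(f-f_0):\nabla\chi\Big|\lesssim F_r\,r\|\nabla\chi\|_2 .\tag{12}$$

We claim that there are $\vartheta,\epsilon_0\in(0,\frac14)$ such that $e(\vartheta r)\le\frac12e(r)$ whenever $h\le\epsilon_0r$ and $F_r\le\epsilon_0e(r)$. By interior estimates, choose $\vartheta$ so that solutions of the homogeneous constant-coefficient systems satisfy this decay with factor $\frac14$.

Suppose no $\epsilon_0$ works. Take a sequence of counterexamples, rescale to $B_1$, and subtract affine functions. This gives functions $\tilde f_i$ with zero mean, zero mean gradient and deviation one. Along a subsequence the coefficients $A_0$ converge, and $\tilde f_i\to\tilde f$ weakly in $H^1$ and strongly in $L^2$. Testing (12) with interpolants shows that $\tilde f$ solves the limiting homogeneous system.

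On each element $|\nabla^2f|\lesssim|\nabla f|$. So the elementwise second derivatives of $\tilde f_i$ are locally bounded in $L^2$ by $Crg(r)/e(r)\to0$. For any cutoff $\zeta$, it follows that $(1-I_h)(\zeta\tilde f_i)\to0$ in $H^1$. Testing (12) with $I_h(\zeta\tilde f_i)$ gives
$$\int\zeta A_0\nabla\tilde f_i:\nabla\tilde f_i\to\int\zeta A_0\nabla\tilde f:\nabla\tilde f .$$
The convergence is therefore strong in $H^1_{\rm loc}$. This contradicts the choice of $\vartheta$ and proves the claim.

If $F_r>\epsilon_0e(r)$, then trivially $e(\vartheta r)\lesssim F_r$. Hence $e(\vartheta r)\le\frac12e(r)+CF_r$ for all $r\ge h/\epsilon_0$ in the chart. Sum over the $O(\ell)$ radii $r_i=\vartheta^ir_0$ down to scale $h$. Successive means of $\nabla f$ differ by $O(e(r_i))$, so
$$g(r_l)\lesssim g(r_0)+\ell F+\sum_{i<l}r_ig(r_i).$$
Since $\sum r_i\lesssim1$, the discrete Gronwall inequality and an inverse estimate at scale $h$ finish the proof. ∎

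The lemma includes complex scalar equations with coercive real part, viewed as real systems.

**Lemma 4.** *Let $P^m=\mathcal B\mathcal M$ and $Q^m=(\mathcal B-\mathcal A)\mathcal M$ on $\Gamma^m$, pulled back to $\Sigma$. Let $1<q<\infty$, let $\tau$ be small, and let $t_{M+1}\le T$. The problem*
$$\frac{\psi^{m-1}-\psi^m}\tau+P^{m-1}\psi^{m-1}-Q^m\psi^m=F^m\quad(1\le m\le M+1),\qquad\psi^{M+1}=0,$$
*has a unique solution, and*
$$\sum_m\tau\Big(\Big\|\frac{\psi^{m-1}-\psi^m}\tau\Big\|_q^q+\|\psi^{m-1}\|_{2j+2,q}^q\Big)\lesssim\sum_m\tau\|F^m\|_q^q .$$
*The same holds on any subinterval, including a single step.*

*Proof.* Reverse time. By (2), the principal symbols satisfy $P\asymp|\zeta|^{2j+2}$ and $0\le Q\le(1-c)P$.

First take constant homogeneous operators on $\mathbb R^2$, and scale to $\tau=1$. The space-time symbol is
$$\mathfrak s=1-e^{-i\vartheta}+P(\zeta)-e^{-i\vartheta}Q(\zeta),\qquad|\vartheta|\le\pi .$$
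We have $\operatorname{Re}\mathfrak s\ge cP$ and $|\mathfrak s|\ge|1-e^{-i\vartheta}|-2P$. Hence $|\mathfrak s|\gtrsim|\vartheta|+|\zeta|^{2j+2}$. Also, for every $l$ and multi-index $\mathbf b$,
$$|\vartheta|^l|\zeta|^{|\mathbf b|}\,|\partial_\vartheta^l\partial_\zeta^{\mathbf b}\mathfrak s|\lesssim|\vartheta|+|\zeta|^{2j+2}.$$
The Marcinkiewicz multiplier theorem on $\mathbb Z\times\mathbb R^2$ therefore applies to $\zeta^{\mathbf b}/\mathfrak s$ for $|\mathbf b|=2j+2$. This bounds the highest derivatives, and the equation then bounds the time difference. The solution operator is causal because $(1+Q)/(1+P)<1$ for $\zeta\ne0$. So the estimate holds on finite intervals with zero initial value.

For variable coefficients, use a fixed fine partition of unity in space and time and freeze the principal coefficients. Their oscillation is absorbed. The commutators consist of lower derivatives and $O(\tau)$ times highest derivatives. Interpolation gives the asserted estimate with the additional term $C\sum\tau\|\psi^m\|_q^q$ on the right. Each $\|\psi^m\|_q^q$ is bounded by a constant times the left side summed up to that time, so Gronwall's inequality removes this term.

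Finally, $I+\tau P^m$ is elliptic of index zero and injective by the one-step estimate. It is therefore invertible. ∎

## 4. One time step

Fix
$$L=h^{-\varepsilon/100},\quad\delta=h+\tau,\quad\beta=L^2\delta,\quad\alpha=L^2\beta^2,\quad p=800/\varepsilon,\quad q=p/(p-1).$$
Since $\delta^2/\tau\le4h^\varepsilon$, for small $h$ we have
$$\alpha\le L^{-90}\tau,\qquad\beta\le L^{-45}\tau^{1/2},\qquad\tau\le L^{-100},\qquad\ell h^{-4/p}=o(L).\tag{13}$$
These relations justify all comparisons of small quantities below. The induction hypothesis is
$$S^m\text{ is admissible},\qquad\|D^m\|_\infty\le\alpha/L,\qquad\|D^m\|_{1,\infty}\le\beta/L.\tag{H$_m$}$$

Assume (H$_m$) throughout this section and drop the index $m$. Write the unknowns as
$$u=\tau I_hv+I_h(\varphi\nu)+w,\qquad\mu_h=I_h\mu+\eta,\qquad(\varphi,\eta,w)\in V\times V\times V_T .$$
Put $\sigma=\|w\|_{1,\infty}$. Let $\mathcal K$ be the set of unknowns with
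$$\|\varphi\|_\infty\le\alpha,\qquad\|\varphi\|_{1,\infty}\le\beta,\qquad\sigma\le\beta,\qquad\|\eta\|_\infty+\|\eta\|_{j,2}\le L^{-10}.$$
Define
$$R=\beta^2+\|d\|_p+\|\varphi\|_p,\qquad E=\begin{cases}\beta\|\eta\|_2,&j=0,\\ \tau\|\eta\|_2,&j=1,\end{cases}\qquad\mathcal C(\psi)=\mathfrak m_S(I_h\mu,\psi)-\int\psi\mathcal M\mu .$$
On $\mathcal K$ we have $R\lesssim\alpha$. Also $|\mathcal C(\psi)|\lesssim\beta\|\psi\|_{j,1}$.

**Lemma 5.** *The scheme is the case $\lambda=1$ of the system*
$$\langle\varphi,\psi\rangle+\tau\mathfrak m_S(\eta,\psi)=\lambda\big(\mathcal R_1(\psi)-\tau\mathcal C(\psi)\big)\qquad(\psi\in V),\tag{E1}$$
$$\lambda a(D,\chi)+b(\varphi,\chi)-\langle\eta,\chi\rangle=\lambda\mathcal R_2(\chi)\qquad(\chi\in V),\tag{E2}$$
$$\mathcal T(w,\omega)=\lambda\mathcal R_3(\omega)\qquad(\omega\in V_T).\tag{E3}$$
*The functionals $\mathcal R_i$ depend continuously on the unknowns, and on $\mathcal K$ they satisfy*
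$$\begin{aligned}
|\mathcal R_1(\psi)|&\lesssim\beta(\tau+\sigma)\|\psi\|_1,\\
|\mathcal R_1(\psi)|&\lesssim\tau(R+\|w\|_{1,2})\|\psi\|_{1,q}+\sigma^2\|\psi\|_1,\\
|\mathcal R_2(\chi)|&\lesssim(R+E+\|w\|_{1,2})\|\chi\|_{1,q},\\
|\mathcal R_3(\omega)|&\lesssim(R+E+L^{-10}\|w\|_{1,2})\|\omega\|_{1,q}.
\end{aligned}$$

*Proof.* Put $N=J(\mathbf x)$ if $\theta=0$, and $N=\int_0^1J(\mathbf x+su)\,ds$ if $\theta=\frac12$. Let $B_S(u,\omega)=\int_SZ(n_S)\nabla u:\nabla\omega$. Since $Z\nabla\mathrm{id}:\nabla\omega=\xi\cdot J'\omega$ on $S$, the scheme pulled back to $\Gamma$ is exactly
$$\int I_h(\psi u)\cdot N+\tau\mathfrak m_S(\mu_h,\psi)=0,\qquad\int I_h(\mu_h\omega)\cdot N=W'(\mathbf x)[\omega]+B_S(u,\omega).\tag{14}$$

*Three facts about $N$.* First,
$$N=n+J'(D\nu+\theta u)+O(\beta^2).\tag{15}$$
Second, on the elements around $y_i$,
$$\partial_l(\mathbf x+su)=e_l+\nu(y_i)\,\partial_l(D+s\varphi)+O(\tau+|\nabla w|).$$
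The middle term drops out of the triple product with $\nu(y_i)$. Therefore, for $f,g\in V$,
$$\Big|\int I_h(fg\nu)\cdot N-\langle f,g\rangle\Big|\lesssim\int(\tau+|\nabla w|)[f][g].\tag{16}$$
Third, for $\omega\in V_T$,
$$\Big|\int\omega\cdot N\Big|\lesssim\beta\|\omega\|_1,\qquad\Big|\int\omega\cdot N\Big|\lesssim\alpha\|\omega\|_{1,1}+\int(\tau+|\nabla w|)|\omega|.\tag{17}$$
Both bounds follow from (10) and (15). For the second, integrate $\omega\cdot J'(D\nu+\theta I_h(\varphi\nu))$ by parts.

*The first equation.* It is (E1) with
$$\mathcal R_1(\psi)=\langle\varphi,\psi\rangle-\tau\int\psi\mathcal M\mu-\int I_h(\psi u)\cdot N .$$
We treat the three parts of $u$ in the last integral.

* The part $I_h(\varphi\nu)$ gives $\langle\varphi,\psi\rangle$. By (16) and $[\varphi]\le\alpha\le\tau$, the error obeys both claimed bounds.
* The part $\tau I_hv$ gives $-\tau\int\psi\mathcal M\mu+O(\tau\beta\|\psi\|_1)$. More precisely, by (8), (10) and (15), its error is
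$$\tau\int\psi v\cdot J'\big(D\nu+\theta I_h(\varphi\nu)+\theta w\big)+O(\tau\beta^2\|\psi\|_{1,1}).$$
Integration by parts bounds this by $C\tau(R+\|w\|_p)\|\psi\|_{1,q}$.
* For the part $w$, apply the two bounds (17) to $I_h(\psi w)\in V_T$. Use $\|I_h(\psi w)\|_{1,1}\lesssim\|w\|_p\|\nabla\psi\|_q+\|w\|_{1,2}\|\psi\|_2$.

This proves both bounds on $\mathcal R_1$.

*The second equation.* For $\omega\in V^3$, Taylor expansion, (10) and (15) give
$$\begin{aligned}
&W'(\mathbf x)[\omega]+B_S(u,\omega)-\int I_h(\mu\omega)\cdot N\\
&\quad=\int(\kappa-\mu)n\cdot\omega+\mathcal T(u,\omega)+W''[D\nu,\omega]-\int\kappa\,\omega\cdot J'(D\nu)+O(\beta^2\|\omega\|_{1,1})\\
&\quad=a(D,I_h(\omega\cdot n))+b(\varphi,I_h(\omega\cdot n))+\mathcal T(w,\omega)+O(R\|\omega\|_{1,q}).
\end{aligned}$$
The last line uses (7), (8) and (10). The scheme equates this expression with $\int I_h(\eta\omega)\cdot N$.

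By (7), (10) and $\|w\cdot n\|_{1,\infty}\lesssim h\beta$,
$$|\mathcal T(w,I_h(\chi\nu))|\lesssim(\beta^2+\|w\|_{1,2})\|\chi\|_{1,1}.\tag{18}$$
Taking $\omega=I_h(\chi\nu)$ and using (16) and (18) gives (E2).

For $\omega\in V_T$ the $a$ and $b$ terms vanish, and we apply (17) to $I_h(\eta\omega)$. If $j=0$, the first bound gives $CE\|\omega\|_2$. If $j=1$, then $\|I_h(\eta\omega)\|_{1,1}\lesssim L^{-10}\|\omega\|_{1,1}$, and the second bound gives $C(\beta^2+E+L^{-10}\|w\|_{1,2})\|\omega\|_{1,1}$. This is (E3). These two classes of test functions span $V^3$. ∎

**Proposition 6.** *The scheme has a solution in $\mathcal K$. For $0\le\lambda\le1$, every solution of (E1)–(E3) in $\mathcal K$ satisfies*
$$\|\eta\|_\infty+\|\eta\|_{j,2}\lesssim\ell\alpha/\tau,\qquad R+E\lesssim\beta\alpha/\tau,\qquad E\lesssim R\ \text{ if }j=1,\tag{19}$$
$$\|w\|_{1,2}\lesssim R+E,\qquad\sigma\lesssim L(\alpha+E),\tag{20}$$
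$$|\lambda a(D,\chi)+b(\varphi,\chi)|\lesssim\delta\|\chi\|_{1,1}\qquad(\chi\in V).\tag{21}$$
*For every $\psi\in W^{2j+2,q}(\Gamma)$ it also satisfies*
$$\Big|\langle\varphi,\Pi\psi\rangle+\tau\int(\lambda D\,\mathcal A+\varphi\,\mathcal B)\mathcal M\psi\Big|\lesssim\mathrm{Err}(\psi),\tag{22}$$
*where*
$$\mathrm{Err}(\psi)=\tau\beta^2\|\psi\|_{2j+2,q}+\tau(R+E)\|\psi\|_{2j+1,q}+\sigma^2\|\psi\|_q .$$

*Proof of (19).* The first bound on $\mathcal R_1$ gives
$$|\langle\varphi,\psi\rangle+\tau\mathfrak m_S(\eta,\psi)|\lesssim\beta(\tau+\sigma)\|\psi\|_{j,1}.\tag{23}$$
If $j=0$, testing with nodal basis functions gives $\tau\|\eta\|_\infty\lesssim\alpha$.

If $j=1$, testing with $\eta$ minus its mean gives $\tau\|\nabla\eta\|_2\lesssim R$. Taking $\chi=1$ in (E2) gives $|\langle\eta,1\rangle|\lesssim\beta$. Hence $\tau\|\eta\|_{1,2}\lesssim R$. In both cases (19) follows.

*Proof of (20).* By (6) and (10), $\mathcal T$ is coercive on $V_T$. Testing (E3) with $w$ gives the first bound. Now (E3), (18) and an inverse estimate give, for all $\omega\in V^3$,
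$$\Big|\int Z\nabla w:\nabla\omega\Big|\lesssim h^{-2/p}(R+E)\|\omega\|_{1,1}.$$
Lemma 3 gives the second bound.

*Proof of (21).* Write $\mathcal G(\chi)=\lambda a(D,\chi)+b(\varphi,\chi)$. By (E2), (19), (20) and an inverse estimate,
$$|\mathcal G(\chi)|\lesssim\delta\|\chi\|_{1,1}+L^{-10}\|\chi\|_1 .$$
Let $s=\alpha/\delta=L^6\delta$ and $\chi_1=I_hG_s\chi$. Then $\|\chi-\chi_1\|_1\lesssim s\|\chi\|_{1,1}$ and $\|\chi_1\|_{1,1}\lesssim\|\chi\|_{1,1}$. So $|\mathcal G(\chi-\chi_1)|\lesssim\delta\|\chi\|_{1,1}$. Interpolation and integration by parts give
$$|\mathcal G(\chi_1)|\lesssim(\beta h+\alpha)\|G_s\chi\|_{2,1}\lesssim\delta\|\chi\|_{1,1}.$$

*Proof of (22).* Take $\chi=\Pi\mathcal M\psi$. Then
$$\mathcal G(\chi)=\int(\lambda D\mathcal A+\varphi\mathcal B)\mathcal M\psi+O(\beta h\|\psi\|_{2j+2,q}).$$
For any $\psi_h\in V$, adding (E1) and $\tau$ times (E2) gives
$$\langle\varphi,\psi_h\rangle+\tau\mathcal G(\chi)=\tau\big(\langle\eta,\chi\rangle-\mathfrak m_S(\eta,\psi_h)\big)+\lambda\big(\mathcal R_1(\psi_h)-\tau\mathcal C(\psi_h)+\tau\mathcal R_2(\chi)\big).\tag{24}$$

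If $j=0$, take $\psi_h=\chi=\Pi\psi$. We have
$$\mathfrak m_S(f,g)=\int I_h(fg)|J(\mathbf x)|,\qquad|J(\mathbf x)|=1+\operatorname{div}(D\nu)+O(\beta^2).$$
So the first bracket in (24) is $O(E\|\psi_h\|_2)$. Integration by parts gives $|\mathcal C(\psi_h)|\lesssim R\|\psi\|_{1,q}$. Lemma 5 and (20) now give (22).

If $j=1$, write $\mathfrak m(f,g)=\int_\Gamma\nabla f\cdot\nabla g$. Define $\psi_h$ by
$$\mathfrak m_S(f,\psi_h)=\mathfrak m(f,\psi)\quad(f\in V),\qquad\int\psi_h=\int\psi .$$
The coefficients of $\mathfrak m_S$ and $\mathfrak m$ differ by $O(\beta)$. The usual energy estimate gives $\|\psi_h-\psi\|_{1,2}\lesssim\beta\|\psi\|_{2,2}$.

For $f\in W^{2,2}$ put $\mathcal E(f)=\mathfrak m_S(I_hf,\psi_h)-\mathfrak m(f,\psi_h)$. Then
$$\begin{aligned}
\mathcal E(f)&=(\mathfrak m_S-\mathfrak m)(I_hf,\psi_h)+\mathfrak m(I_hf-f,\psi_h-\psi)+\int(I_hf-f)\mathcal M\psi\\
&=(\mathfrak m_S-\mathfrak m)(f,\psi)+O(\beta^2\|f\|_{2,2}\|\psi\|_{2,2}).
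\end{aligned}$$
Up to $O(\beta^2)$, the coefficient of $\mathfrak m_S-\mathfrak m$ is linear in $(D,\nabla D)$ with smooth coefficients. Integrating $\nabla D$ by parts and using $p\ge4$ gives
$$|\mathcal E(f)|\lesssim R\|f\|_{2,2}\|\psi\|_{2,2}.$$
With $f=\mu$ this gives $|\mathcal C(\psi_h)|\lesssim R\|\psi\|_{2,2}$.

The definition of $\psi_h$ also gives
$$\mathcal E(f)=\int(I_hf-f)\mathcal M\psi+\int(\psi-\psi_h)\mathcal Mf .$$
Choosing $\mathcal Mf=\psi-\psi_h$ yields $\|\psi-\psi_h\|_2\lesssim R\|\psi\|_{2,2}$. Hence
$$|\langle\varphi,\psi_h-\Pi\psi\rangle|\lesssim\alpha R\|\psi\|_{2,2}\lesssim\tau R\|\psi\|_{3,q}.$$

The first bracket in (24) equals $\langle\eta,\chi\rangle-\int\eta\mathcal M\psi$. It is bounded by a constant times
$$h^2\|\eta\|_{1,2}\|\chi\|_{1,2}+\|\eta\|_\infty\|\chi-\mathcal M\psi\|_1\lesssim h^2\|\psi\|_{4,q}.$$
Finally $\sigma^2\lesssim L^2\alpha^2\le\tau\beta^2$. So Lemma 5 bounds the remaining terms, and (22) follows.

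*Existence.* We show that every solution in $\mathcal K$ lies in its interior. For $\eta$ and $w$ this follows from (19), (20) and (13). By (21), (H$_m$) and Lemma 3,
$$\|\varphi\|_{1,\infty}\lesssim\ell\beta/L=o(\beta).$$

Given $\|F\|_q=1$, solve $\psi+\tau\mathcal B\mathcal M\psi=F$. Lemma 4 and interpolation give $\|\psi\|_{l,q}\lesssim\tau^{-l/(2j+2)}$ for $0\le l\le2j+2$. By (11) and (22),
$$\Big|\int\varphi F\Big|\lesssim h\alpha\tau^{-1/2}+\alpha/L+\beta^2+\tau^{1/(2j+2)}(R+E)\lesssim\alpha/L .$$
In the last step we used $R+E\lesssim\beta\alpha/\tau$ if $j=0$, and $R+E\lesssim\alpha$ if $j=1$. Thus $\|\varphi\|_\infty\lesssim h^{-2/p}\alpha/L=o(\alpha)$.

At $\lambda=0$ the system is linear and invertible. Indeed, (E3) gives $w=0$, and (E1)–(E2) give $b(\varphi,\varphi)+\tau\mathfrak m_S(\eta,\eta)=0$. So $\varphi=0$, and then $\eta=0$ by (E2). Homotopy invariance of the Brouwer degree on $\mathcal K$ gives a solution at $\lambda=1$. ∎

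## 5. Passing to the next surface

Take the solution from Proposition 6. A superscript $+$ denotes level $m+1$. Put
$$d_i^+=\mathcal D^+(X_i^{m+1}),\qquad\hat y_i^m=(Y^m)^{-1}\pi^m(X_i^m)\in\Sigma .$$

**Lemma 7.** *At the nodes, $d^+=d+\varphi+\zeta$, where*
$$|\zeta_i|\lesssim\tau(|d_i|+|\varphi_i|+|w_i|)+\sigma^2,\qquad\|\zeta\|_{\rm Lip}\lesssim\beta^2.\tag{25}$$
*Also*
$$\|\hat y^{m+1}-\hat y^m\|_{\rm Lip}\lesssim\tau\beta+\sigma.\tag{26}$$
*If $S^{m+1}$ is admissible, then $\Lambda=\pi^+\circ(\mathbf x+u):\Gamma^m\to\Gamma^{m+1}$ identifies finite element functions with equal nodal values, and*
$$\|\Lambda-\mathrm{id}\|_{1,\infty}\lesssim\tau+\sigma,\qquad\|D^+\circ\Lambda-D-\varphi\|_{1,2}\lesssim\beta(\tau+\sigma+\|\varphi\|_{1,2}).\tag{27}$$

*Proof.* Put $g=\mathrm{id}+\tau v$, and for small $s\in\mathbb R$, $\omega\in\mathbb R^3$ let
$$F(y,s,\omega)=g(y)+s\nu(y)+(I-nn^T)\omega .$$
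The point $g(y)+s\nu^+(g(y))$ has new coordinates $(g(y),s)$. It differs from $F$ by $(I-nn^T)\omega$ plus a uniformly smooth multiple of $\tau s$. At that point, $\nabla\mathcal D^+$ equals $n(y)$ plus uniformly smooth multiples of $\tau$ and $s$. Taylor's formula therefore gives the following, with uniformly smooth coefficients:

* $\pi^+(F)-g(y)$ is a combination of $\tau s$ and $\omega$. The same is true after applying $(Y^{m+1})^{-1}$ to both points.
* $\mathcal D^+(F)-s$ is a combination of $\tau s$, $\tau\omega$, $s\omega$ and $\omega\otimes\omega$.

Since $X_i^{m+1}=F(y_i,d_i+\varphi_i,w_i)$ and $|d_i+\varphi_i|\le\tau$, the product rule gives (25) and (26).

Between the nodes, $\mathbf x+u=F(y,D+\varphi,w)+u'$, where
$$u'=\tau(I_hv-v)+(I_h(\varphi\nu)-\varphi\nu)+(w\cdot n)n .$$
By (10), $\|u'\|_{1,r}\lesssim h(\tau+\sigma+\|\varphi\|_{1,r})$. The same two expansions give (27). ∎

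## 6. Closing the induction

Since $d^0=0$, (H$_0$) follows from (9). Assume (H$_m$) for $m\le M$, with $t_{M+1}\le T$ and all steps solved by Proposition 6. We prove (H$_{M+1}$). Subscripts on $R,E,\sigma$ indicate the step.

### Step 1. The accumulated tangential error

We claim that
$$\sum_{m\le M}\tau E_m^2\lesssim\beta^4\qquad\text{if }j=0.\tag{28}$$
Let $j=0$ and $m<M$. Testing (23) with $\eta$ and (E2) with $\varphi$ gives
$$a(D,\varphi)+b(\varphi,\varphi)+\tau\mathfrak m_S(\eta,\eta)\lesssim(\alpha+E)\|\varphi\|_{1,2}+(\tau+\sigma)E .$$
Put $A_m=\frac12a^m(D^m,D^m)$. By (27) and $a\le b$,
$$A_{m+1}-A_m\le a(D,\varphi)+\tfrac12b(\varphi,\varphi)+C\beta^2(\tau+\sigma+\|\varphi\|_{1,2}).$$
Combine these, absorb $\|\varphi\|_{1,2}$, and use $\sigma\lesssim\tau+LE$ and (13). This gives
$$A_{m+1}-A_m+c\tau\|\eta\|_2^2\lesssim\tau\beta^2+\tau E+LE^2 .$$
Here $E=\beta\|\eta\|_2$ and $L\beta^2=o(\tau)$. Young's inequality therefore reduces the right side to $C\tau\beta^2$, with a smaller $c$. Since $A_0\lesssim h^2$, summation gives $\sum_{m<M}\tau\|\eta^m\|_2^2\lesssim\beta^2$. The remaining term satisfies $\tau E_M^2\lesssim\beta^2\alpha^2/\tau\le\beta^4$ by (19). This proves (28).

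If $j=1$, then $E_m\lesssim\alpha$. So for both flows, (20) and Cauchy–Schwarz give
$$\sum_{m\le M}\sigma_m^2\lesssim L^2\alpha^2/\tau\le\beta^2,\qquad\sum_{m\le M}\sigma_m\lesssim L\alpha/\tau.\tag{29}$$

### Step 2. The mesh

Summing (26) gives $\|\hat y^{M+1}-X^0\|_{\rm Lip}\lesssim\beta+L\alpha/\tau\lesssim L\alpha/\tau$. By (25), $\|d^{M+1}\|_{\rm Lip}\lesssim\beta$. Therefore
$$\|X^{M+1}-Y^{M+1}(X^0)\|_{\rm Lip}\lesssim L\alpha/\tau=o(1),\tag{30}$$
and $S^{M+1}$ is admissible.

### Step 3. The gradient of the height

Identify the finite element spaces by their nodal values. Their Sobolev norms are uniformly equivalent. Let $\mathbf A,\mathbf B:V\to V'$ represent $a^M,b^M$, and give $V'$ the norm dual to $\|\cdot\|_{1,1}$.

By (21), (9) and (25), for $m\le M$,
$$|a^m(d^m,\chi)+b^m(d^{m+1}-d^m,\chi)|\lesssim\delta\|\chi\|_{1,1}.$$
By (27), consecutive forms differ by $O(\beta)$ on $W^{1,\infty}\times W^{1,1}$. Since $\|d^m\|_{1,\infty}\lesssim\beta$ and $\beta^2\le\delta$, we obtain
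$$\mathbf Bd^{m+1}-(\mathbf B-\mathbf A)d^m=f^m,\qquad\|f^m\|_{V'}\lesssim\delta(1+M-m).$$
Hence
$$d^{M+1}=\sum_{l=0}^MU_lf^{M-l},\qquad U_l=(I-\mathbf B^{-1}\mathbf A)^l\mathbf B^{-1}.$$

The $U_l$ are the Taylor coefficients of $s\mapsto(\mathbf B-s(\mathbf B-\mathbf A))^{-1}$. On tangent vectors, $0\le z-H\le(1-c)z$. So there is a fixed $s_0>1$ such that $b-s(b-a)$ has uniformly coercive real part for complex $|s|\le s_0$. By Lemma 3, its inverse has norm $O(\ell)$ from $V'$ to $W^{1,\infty}$. Cauchy's estimate gives $\|U_l\|\lesssim\ell s_0^{-l}$. With (9),
$$\|D^{M+1}\|_{1,\infty}\lesssim\ell\delta=o(\beta/L).$$

### Step 4. The height

Pull all functions back to $\Sigma$ by the maps $Y^m$. Put
$$x_l=\Big(\sum_{m\le l}\tau\|d^m\|_p^p\Big)^{1/p}.$$
Take $F^1,\dots,F^{M+1}$ with $\sum\tau\|F^m\|_q^q=1$, and let $\psi^m$ solve the problem in Lemma 4. In particular $\max_m\|\psi^m\|_q\lesssim1$.

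Apply (22) at step $m$ to $\psi^m$, with $\lambda=1$. We rewrite its two terms, each with error $O(\mathrm{Err}_m(\psi^m))$.

*The first term becomes*
$$\langle d^{m+1},\Pi^{m+1}\psi^m\rangle_{m+1}-\langle d^m,\Pi^m\psi^m\rangle_m .$$
To see this, substitute $\varphi=d^{m+1}-d^m-\zeta$ at the nodes. The contribution of $\zeta$ is controlled by (25) and (20). By (27), the weights $c_i$ change by a factor $1+O(\tau+\sigma_m)$.

It remains to compare the nodal values $(G_h\psi^m)(\hat y_i^m)$ and $(G_h\psi^m)(\hat y_i^{m+1})$. Join the two points by the projection onto $\Sigma$ of their segment. By admissibility, the intermediate points for different $i$ remain $ch$-separated. On any such set, local averaging gives
$$\Big(\sum_ih^2|\nabla G_h\psi^m|^q\Big)^{1/q}\lesssim\|\psi^m\|_{1,q}.$$
So, by (26), changing both weights and points costs at most
$$C(\tau+\sigma_m)R_m\|\psi^m\|_{1,q}\lesssim\tau(R_m+E_m)\|\psi^m\|_{1,q}.$$
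Here we used $\sigma_m\lesssim\tau+LE_m$ and $LR_m\lesssim\tau$.

*The second term becomes*
$$\tau\int_{\Gamma^{m+1}}d^{m+1}P^m\psi^m-\tau\int_{\Gamma^m}d^mQ^m\psi^m .$$
Indeed, (9), (25) and (27) give $D^m=d^m+O(\beta^2)$ and $\varphi^m=d^{m+1}-d^m+O(\beta^2)$ uniformly on $\Sigma$. The area elements differ by $O(\tau)$, and $\tau\alpha\le\beta^2$.

Now sum over $0\le m\le M$, using $d^0=0$ and $\psi^{M+1}=0$. By (11) and the equation for $\psi$,
$$\Big|\sum_{m=1}^{M+1}\tau\int_{\Gamma^m}d^mF^m\Big|\lesssim\sum_{m=0}^M\mathrm{Err}_m(\psi^m)+h\alpha\sum_{m=1}^{M+1}\|\psi^{m-1}-\psi^m\|_{1,q}.$$

The inequality $\|f\|_{1,q}\lesssim\tau^{-1/2}\|f\|_q+\tau^{1/2}\|f\|_{2,q}$ bounds the last term by $Ch\alpha\tau^{-1/2}\lesssim\beta^2$. The terms of $\mathrm{Err}_m$ containing $\tau\beta^2$ or $\sigma_m^2$ sum to $O(\beta^2)$, by Lemma 4 and (29). If $j=1$, then $E_m\lesssim R_m$. If $j=0$, then (28) and interpolation give
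$$\sum\tau E_m\|\psi^m\|_{1,q}\lesssim\beta^2\Big(\max_m\|\psi^m\|_q\sum\tau\|\psi^m\|_{2,q}\Big)^{1/2}\lesssim\beta^2 .$$

Only $\sum\tau R_m\|\psi^m\|_{2j+1,q}$ remains. We have $R_m\lesssim\beta^2+\|d^m\|_p+\|d^{m+1}\|_p$. For any fixed $s>0$,
$$\|\psi^m\|_{2j+1,q}\le s\|\psi^m\|_{2j+2,q}+C_s\sum_{l>m}\|\psi^{l-1}-\psi^l\|_q .$$
Exchange the sums and apply Hölder's inequality and Lemma 4. Taking the supremum over $F$ gives
$$x_{M+1}\le Cs\,x_{M+1}+C_s\beta^2+C_s\Big(\sum_{l\le M+1}\tau x_l^p\Big)^{1/p}.$$
The same inequality holds for all smaller $M$. Choose $s$ small and apply the discrete Gronwall inequality to $x_l^p$. This gives $x_{M+1}\lesssim\beta^2$.

An inverse estimate, $\tau\ge h^2$ and (9) now give
$$\|D^{M+1}\|_\infty\lesssim\tau^{-1/p}h^{-2/p}\beta^2\le h^{-4/p}\beta^2=o(L\beta^2)=o(\alpha/L).$$
This proves (H$_{M+1}$). No constant depended on $M$, so the induction reaches time $T$.

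## 7. Uniqueness and conclusion

Let $(u,\mu_h)$ be the constructed solution of a step. Let $(u',\mu_h')$ be another solution with $\|\nabla u'\|_\infty\le c_1$, and let $N'$ be its counterpart of $N$. Put $\omega=u'-u$ and $\vartheta=\mu_h'-\mu_h$. For small $h$,
$$N'=n+O(c_1),\qquad N'-N=\theta J'\omega+O(c_1|\nabla\omega|),\qquad\|\mu_h-\kappa\|_\infty=o(1).$$
Subtracting the two copies of (14) gives, for $\psi\in V$ and $\tilde\omega\in V^3$,
$$\int I_h(\psi\omega)\cdot N'+\tau\mathfrak m_S(\vartheta,\psi)=O(\beta\|\psi\|_2\|\omega\|_{1,2}),$$
$$\mathcal T(\omega,\tilde\omega)-\int I_h(\vartheta\tilde\omega)\cdot N'=O(c_1\|\omega\|_{1,2}\|\tilde\omega\|_{1,2}).$$

Put $\Xi^2=\|\omega\|_{1,2}^2+\tau\|\vartheta\|_{j,2}^2$. We use three choices of test functions.

* Taking $\tilde\omega=I_hn$ bounds a positively weighted mean of $\vartheta$ by $C\|\omega\|_{1,2}$. Hence $\Xi^2\lesssim\|\omega\|_{1,2}^2+\tau\mathfrak m_S(\vartheta,\vartheta)$.
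* Taking $\psi=I_h(\omega\cdot n)$ gives $\|\omega\cdot n\|_2^2\lesssim(c_1+\tau^{1/2}+\beta)\Xi^2$.
* Taking $(\psi,\tilde\omega)=(\vartheta,\omega)$ and adding gives $\mathcal T(\omega,\omega)+\tau\mathfrak m_S(\vartheta,\vartheta)\lesssim(c_1+\beta\tau^{-1/2})\Xi^2$.

By (6) and (13), $\Xi^2\lesssim(c_1+o(1))\Xi^2$. So $\Xi=0$ if $c_1$ is a small fixed constant. If $\theta=0$, then $N'=N$ and no bound on $u'$ is needed. The constructed solution has $\|\nabla u\|_\infty\lesssim\beta=o(1)$. Together with admissibility, this proves (a).

By (H$_m$), $S^m$ is a graph over $\Gamma^m$ with height at most $L^5\delta^2$ and slope at most $L\delta$. The surface $\Gamma^m$ is smoothly $O(\tau)$-close to $\Gamma_*(t_m)$, and $L^5\delta^2\le\tau$. This proves (b).

Part (c) follows from (30), (19), $\mu=\kappa+O(\tau)$, and
$$L\alpha/\tau=L^7\delta^2/\tau\lesssim h^{-\varepsilon/10}(\tau+h^2/\tau).\qquad∎$$
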